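\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\Lb}{\mathbf L^\flat}
\newcommand{\bN}{\mathbf N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Fully nonlinear nonlocal obstacle problems]{Fully nonlinear nonlocal obstacle problems: optimal regularity and smooth free boundaries without convexity}
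\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the obstacle problem for fully nonlinear integro-differential operators of order $2s$ built on smooth stable kernels. For every uniformly elliptic nonlinearity of class $C^1$, convex or not, we prove that solutions have the optimal regularity $C^{1+s}$ around all free boundary points, and that the free boundary is $C^{1,\alpha}$ around regular points. If the data are smooth, or analytic, then so is the regular part of the free boundary.

For fully nonlinear operators, regularity of the free boundary was previously available only under a convexity assumption, and only in the class $C^{1,\alpha}$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a jump process can be stopped at any time, and that the law of its jumps is controlled, uncertain, or chosen by an opponent. The value function then solves an obstacle problem
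\begin{equation}\label{obstacle}
\min\{Iu,\ u-\varphi\}=0\quad\text{in }B_1\subset\Rn,
\end{equation}
where $I$ is a fully nonlinear integro-differential operator of order $2s$, $s\in(0,1)$. If the same agent controls and stops the process, then $-I$ is convex. In a game this convexity is lost.

The regularity theory for \eqref{obstacle} has three basic goals:
\begin{itemize}
\item[(a)] to show that $u$ is $C^{1+s}$ across the free boundary $\partial\{u>\varphi\}$;
\item[(b)] to single out the regular points, where $u-\varphi$ vanishes exactly to order $1+s$, and to show that they form a $C^{1,\alpha}$ hypersurface;
\item[(c)] to show that this hypersurface is smooth, or analytic, when the data are.
\end{itemize}

Much is known when $I$ is linear. For the fractional Laplacian, (a) and (b) are due to Caffarelli, Salsa, and Silvestre \cite{CSS}, following \cite{Sil}, and (c) was proved in \cite{KPS,DS,JN,KRS}. For general stable operators, (b) was obtained by Caffarelli, Ros-Oton, and Serra \cite{CRS}, (a) by Figalli, Ros-Oton, and Serra \cite{FRS}, and the $C^\infty$ part of (c) by Abatangelo and Ros-Oton \cite{AR}; see also \cite{BRW}. Local estimates are proved in \cite{RTW}, inhomogeneous kernels are treated in \cite{RW}, and higher regularity in the parabolic problem in \cite{SW}.

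In the fully nonlinear case the reference result is \cite[Theorem 1.3]{CRS}. It gives (b), and (a) near regular points, for problems posed in the whole space with $-I$ convex. Convexity is essential in that proof, since it makes the solution semiconvex and its blow-ups convex. Even so, the theorem leaves room for free boundary points at which $u-\varphi$ is only known to vanish to an order slightly above $2s$. To our knowledge, (a) at all free boundary points and (c) have remained open for smooth convex operators, and all three questions have remained open without convexity. For second order fully nonlinear equations, (c) is the classical theorem of Kinderlehrer and Nirenberg \cite{KN}.

Here we settle (a), (b), and (c) for differentiable operators, with no convexity assumption. Let $n\ge2$, let $X$ be a real Banach space, and let
\begin{equation}\label{K}
\bK:\Rn\setminus\{0\}\to X\quad\text{be $C^\infty$, even, and homogeneous of degree $-n-2s$.}
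\end{equation}
Our operators are
\begin{equation}\label{I}
Iu(x)=F\big(x,\bL u(x)\big),\qquad
\bL u(x)=\frac12\int_{\Rn}\big(2u(x)-u(x+y)-u(x-y)\big)\bK(y)\,dy .
\end{equation}
The function $F:B_1\times X\to\R$ is continuous and uniformly elliptic: for some $\lambda,\Lambda>0$ and all $x,p,q$,
\begin{equation}\label{ell}
\begin{gathered}
\inf_{\ell\in\cE}\ell(p)\le F(x,q+p)-F(x,q)\le\sup_{\ell\in\cE}\ell(p),\\
\cE:=\big\{\ell\in X^*:\ \|\ell\|\le\Lambda,\ \ \ell(\bK)\ge\lambda\text{ on }\Sn\big\}.
\end{gathered}
\end{equation}
With $X=\R^m$ this describes nonlinear combinations $F(x,L_1u,\dots,L_mu)$ of stable operators. With $\bK(y)=y\otimes y\,|y|^{-n-2s-2}$ it describes elliptic functions of the fractional Hessian, as in \cite{Yu}. With $X=\ell^\infty$ it contains the Bellman and Isaacs operators with uniformly smooth stable kernels.

At a free boundary point $x_0$, the integral defining $\bL u(x_0)$ always converges absolutely; see Lemma \ref{lem:small}. We need $F$ to be differentiable only near $(x_0,\bL u(x_0))$.

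\begin{theorem}\label{thm:main}
Let $I$ be as in \eqref{K}--\eqref{ell}, let $\varphi\in C^3(B_1)$, and let $u\in C(B_1)\cap L^\infty(\Rn)$ be a viscosity solution of \eqref{obstacle}. Let $x_0\in\partial\{u>\varphi\}\cap B_1$, and assume that $F$ is $C^1$ in a neighbourhood of $(x_0,\bL u(x_0))$. Let $0<\alpha<\min\{s,1-s\}$.

Then, there are a ball $B$ centred at $x_0$ and a constant $C$ such that:
\begin{itemize}
\item[(i)] $u\in C^{1+s}(B)$.
\item[(ii)] For every $z\in\partial\{u>\varphi\}\cap B$ there are $c_z\ge0$ and $e_z\in\Sn$ with
\[
\big|u(x)-\varphi(x)-c_z\big((x-z)\cdot e_z\big)_+^{1+s}\big|\le C|x-z|^{1+s+\alpha}\qquad\text{for }x\in B,
\]
and $c_z$ depends continuously on $z$.
\item[(iii)] If $c_{x_0}>0$, the free boundary is a $C^{1,\alpha}$ graph around $x_0$.
\end{itemize}
\end{theorem}

We call $x_0$ a \emph{regular point} if $c_{x_0}>0$. Such points do occur (Remark \ref{rem:example}), so the exponent in (i) is optimal. Our second result is a nonlocal Kinderlehrer--Nirenberg theorem.

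\begin{theorem}\label{thm:smooth}
In the setting of Theorem \ref{thm:main}, let $x_0$ be a regular point. Assume that $\varphi$ is $C^\infty$ near $x_0$ and that $F$ is $C^\infty$ near $(x_0,\bL u(x_0))$.

Then, the free boundary is a $C^\infty$ hypersurface around $x_0$. It is real analytic around $x_0$ if $\varphi$ and $F$ are analytic near these points and $\bK$ is analytic in $\Rn\setminus\{0\}$.
\end{theorem}

The ball and the constant in Theorem \ref{thm:main} depend on the solution. We make no claim at points where $F$ fails to be $C^1$, nor for rough kernels; both are allowed in the convex result of \cite{CRS}.

\subsection{Strategy of the proof}

In a second order obstacle problem, $u-\varphi$ vanishes to the same order as the equation, and blow-ups retain the nonlinearity. Here the expected order $1+s$ exceeds $2s$. This suggests that blow-ups should solve a \emph{linear} obstacle problem, whatever $F$ is.

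To make this work for a viscosity solution, we first show that $u-\varphi=o(r^{2s})$ in balls of radius $r$ centred on the free boundary, uniformly as the centre approaches $x_0$. This uses ellipticity alone. The uniformity comes from the identity $F(x_0,\bL u(x_0))=0$, which rules out concentration in the integrals $\bL u(z)$ at nearby contact points.

We then blow up the difference between $u-\varphi$ and the closest profile $c(x\cdot e)_+^{1+s}$. The compactness scheme is that of Ros-Oton and Serra \cite{RS}. The limits grow too fast for $\bL$ to be defined, so equations are read modulo constants, following Dipierro, Savin, and Valdinoci \cite{DSV} and Abatangelo and Ros-Oton \cite{AR}. In our setting the constants lie in $X$ and enter the argument of $F$, so their size has to be controlled. The profile can be subtracted inside a nonlinear equation because \emph{all} stable operators map it to a constant in $\{x\cdot e>0\}$. The limits are classified with the help of two linear results, taken from \cite{RTW} and \cite{AR}. An interior estimate for small solutions, of the type proved by Savin \cite{Sav} and Yu \cite{Yu}, then completes the proof of Theorem \ref{thm:main}.

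\subsection{On the proof of Theorem \ref{thm:smooth}}

The proofs of (c) in \cite{DS,JN,AR,BRW} differentiate the equation and study quotients of derivatives of $u-\varphi$. For a nonlinear operator, this produces coefficients that depend on $\bL u$, which is singular across the free boundary.

We use instead a partial hodograph transform, in the tradition of \cite{KN}, with $(u-\varphi)^{1/(1+s)}$ as the last coordinate. The solution becomes the fixed function $(y_n)_+^{1+s}$, and the unknown is the change of variables. The main estimate, Proposition \ref{prop:N}, says that $\bL(u-\varphi)$, read in these coordinates, depends smoothly or analytically on the change of variables \emph{with no loss of derivatives}. We conclude by treating tangential translations as parameters. This device is due to Angenent \cite{Ang}, and was used by Koch, R\"uland, and Shi \cite{KRS} for the local extension of the fractional Laplacian.

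\subsection{Organization of the paper}

Section \ref{sec:tools} sets up equations modulo constants and collects the linear results that we use. The expansion at free boundary points is obtained in Section \ref{sec:expansion}, and Theorem \ref{thm:main} in Section \ref{sec:optimal}. Section \ref{sec:hodograph} studies $\bL$ in hodograph coordinates, and Section \ref{sec:final} gives the proof of Theorem \ref{thm:smooth}. An abstract lemma is left to the appendix.

\subsection{Notations}

We fix $\alpha$ as in Theorem \ref{thm:main} and set
\[
\beta=1+s+\alpha,\qquad \gamma=\beta-2s=1+\alpha-s\in(0,1).
\]
We also fix $\beta'$ with $\beta<\beta'<\min\{2,1+2s\}$. For $\mu\notin\mathbb N$, $C^\mu$ is the usual H\"older space. We write $t_-=\max\{-t,0\}$ and $B_r^+=B_r\cap\{x_n>0\}$. Derivatives in Banach spaces are Fr\'echet derivatives. The extremal operators are
\[
M^-v=\inf_{\ell\in\cE}\ell(\bL v),\qquad M^+v=\sup_{\ell\in\cE}\ell(\bL v)=-M^-(-v).
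\]
They have the sign of $(-\Delta)^s$, so that $M^-v\le0$ is a subsolution condition.

\section{Nonlocal equations modulo constants}\label{sec:tools}

Inequalities are understood in the viscosity sense of \cite{CS09}: one replaces the function by the test function near the touching point, and evaluates $\bL$ there. Test functions of class $C^{1+s}$ are admissible. Indeed, one can make the contact strict and mollify, and the values of $\bL$ converge because $1+s>2s$. We will also use that, if $v\ge0$ in $\Rn$, the inequality $M^-v\le0$ holds automatically at the zeros of $v$.

\subsection{The renormalized operator}

Let $|v|\le C_0(1+|x|)^{\beta'}$ in $\Rn$. For $R\ge1$ and $|x|<R$ we set
\begin{equation}\label{Lflat}
\begin{gathered}
\Lb v(x):=\bL(v\chi_{B_R})(x)+T_Rv(x),\\
T_Rv(x):=\int_{B_R\setminus B_1}v\,\bK-\int_{\Rn\setminus B_R}v(y)\big(\bK(y-x)-\bK(y)\big)\,dy .
\end{gathered}
\end{equation}
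This does not depend on $R$. Since $\beta'<1+2s$, we have $\|T_Rv\|_{C^j(B_{R/2})}\le C_{j,R}\,C_0$ for all $j$. A viscosity inequality involving $\Lb v$ means the corresponding inequality for $v\chi_{B_R}$, with $T_Rv$ regarded as a given function. If $L=\ell\circ\bL$, we write $L^\flat=\ell\circ\Lb$.

For bounded $v$ one has $\Lb v=\bL v+\int_{\Rn\setminus B_1}v\,\bK$. Hence, by truncation, $V=v(x_1+\rho\,\cdot)$ satisfies
\begin{equation}\label{scaling}
\Lb v(x_1+\rho x)=\rho^{-2s}\Lb V(x)+\int_{\Rn}v(y)\big(\bK(y)\chi_{\{|y|>1\}}-\bK(y-x_1)\chi_{\{|y-x_1|>\rho\}}\big)dy .
\end{equation}

\subsection{Half-space profiles}

For $b=ce$, with $c\ge0$ and $e\in\Sn$, let $\Psi_b(x)=c\,(x\cdot e)_+^{1+s}$. If $b\ne0$, then
\begin{equation}\label{tangent}
\frac{d}{dt}\Big|_{t=0}\Psi_{b+th}(x)=(S_eh\cdot x)(x\cdot e)_+^s,\qquad S_e:=(1+s)\mathrm{Id}-s\,e\otimes e,
\end{equation}
and $S_e$ is invertible. Moreover, $\int_{\Sn}\Psi_b(\theta)\theta\,d\theta$ is a fixed positive multiple of $b$. These two facts give
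\begin{equation}\label{bilip}
C^{-1}|b-b'|\le\rho^{-1-s}\|\Psi_b-\Psi_{b'}\|_{L^\infty(B_\rho)}\le C|b-b'|.
\end{equation}

\begin{lemma}\label{lem:profile}
There are bounded maps $\mathbf a,\mathbf m:\Sn\to X$ and $c_0>0$ such that
\begin{equation}\label{profile}
\Lb\Psi_e=\mathbf a(e)+\mathbf m(e)\,(x\cdot e)_-^{1-s}\quad\text{in }\Rn,
\end{equation}
and $\ell(\mathbf m(e))\ge c_0$ for $\ell\in\cE$. If $l$ is affine, then $\Lb l$ is constant, and $\Lb\big(l\,(x\cdot e)_+^s\big)$ is constant in $\{x\cdot e>0\}$. These identities hold for every kernel as in \eqref{K}, elliptic or not.
\end{lemma}

\begin{proof}
In polar coordinates,
\begin{equation}\label{1D}
\bL\big(g(x\cdot e)\big)=c_s\Big(\int_{\Sn}|\theta\cdot e|^{2s}\bK(\theta)\,d\theta\Big)\,\big((-\Delta)^s_{\R}g\big)(x\cdot e),\qquad c_s>0 .
\end{equation}
Recall that $(-\Delta)^s_\R t_+^s$ vanishes for $t>0$, and is a negative multiple of $|t|^{-s}$ for $t<0$.

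If $v$ is locally Lipschitz and $|\nabla v|\le C(1+|x|)^s$, then $\nabla\Lb v=\bL\nabla v$ wherever $v$ is smooth. To see this, multiply $v$ by a smooth cutoff at scale $R$ and let $R\to\infty$. This shows that $\Lb l$ is constant. It also gives \eqref{profile} by integration, since $\Lb\Psi_e$ is continuous. Here $\mathbf a(e)=-\int_{B_1}\Psi_e\bK$, and $\mathbf m(e)$ is a fixed positive multiple of the integral in \eqref{1D}. The claim on $l\,(x\cdot e)_+^s$ follows from \eqref{1D} when $l$ is constant. When $l$ is linear, it follows by differentiating in $b$ and using \eqref{tangent}.
\end{proof}

\begin{remark}\label{rem:example}
Let $u=\Psi_e\chi_{B_2}$ and $\varphi=0$. By \eqref{profile}, $\bL u=P+\mathbf m(e)(x\cdot e)_-^{1-s}$ in $B_1$, with $P$ smooth. So, for any $F_0:X\to\R$ satisfying \eqref{ell}, $u$ solves \eqref{obstacle} with $F(x,p)=F_0(p)-F_0(P(x))$, and it is no better than $C^{1+s}$.
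\end{remark}

\subsection{Known estimates}

We will use the following results. Here $L=\ell\circ\bL$ with $\ell\in\cE$. It is a stable operator with a smooth positive kernel, and for such an operator continuous viscosity and distributional solutions coincide \cite{FR}.

\begin{itemize}
\item[(K1)] \cite[Theorem 12.1]{CS09} If $v\in L^\infty(\Rn)\cap C(\overline B_1)$ satisfies $M^-v\le C_0$ and $M^+v\ge-C_0$ in $B_1$, then $\|v\|_{C^\mu(B_{1/2})}\le C(\|v\|_{L^\infty(\Rn)}+C_0)$ for some $\mu>0$.
\item[(K2)] \cite[Theorem 5.1]{CS11} If $v\in L^\infty(\Rn)\cap C(\overline B_1)$ satisfies $M^-v\le C_0$ in $B_1$, with $C_0\ge0$, then $\sup_{B_{1/2}}v\le C\big(C_0+\int|v|(1+|y|)^{-n-2s}dy\big)$.
\item[(K3)] \cite[Chapter 2]{FR} If $Lv=g$ in $B_1$, $\mu>0$, and $\mu,2s+\mu\notin\mathbb N$, then $\|v\|_{C^{2s+\mu}(B_{1/2})}\le C(\|v\|_{L^\infty(\Rn)}+\|g\|_{C^\mu(B_1)})$.
\item[(K4)] \cite[Theorem 3.10, with $k=1$]{AR} If $v\in C(\Rn)$, $|v|\le C(1+|x|)^\beta$, $v=0$ in $\{x\cdot e\le0\}$, and $L^\flat v$ is constant in $\{x\cdot e>0\}$, then $v=l\,(x\cdot e)_+^s$ with $l$ affine.
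\item[(K5)] \cite[Corollary 1.4]{RTW} If $\min\{Lv,v-\phi\}=0$ in $B_1$ and $0\in\partial\{v>\phi\}$, then for some $b\in\Rn$ we have $|v-\phi-\Psi_b|\le C(\|\phi\|_{C^3(B_1)}+\|v\|_{L^\infty(\Rn)})|x|^{\beta'}$ in $B_{1/4}$.
\item[(K6)] \cite{Gru}, \cite[Theorem 1.4]{AR} Let $D$ be a bounded $C^\infty$ domain, and let $d\in C^\infty(\overline D)$ be comparable to $\dist(\cdot,\partial D)$. If $v\in C(\Rn)$, $Lv=g$ in $D$, and $v=0$ outside $D$, then $\|v/d^s\|_{C^{1+\alpha}(\overline D)}\le C\|g\|_{C^\gamma(\overline D)}$.
\end{itemize}

\subsection{Barriers and global solutions}

\begin{lemma}\label{lem:barrier}
There is $C$ such that the following holds whenever $|v|\le1$ in $\Rn$.
\begin{itemize}
\item[(a)] Let $v\in C(B_\rho(x_1))$ and $\kappa>C\rho^{-2s}$. If $M^-v\le-\kappa$ in $B_\rho(x_1)\cap\{v>0\}$, then $v(x_1)\le0$. Moreover, neither $M^-v\le-\kappa$ nor $M^+v\ge\kappa$ can hold in all of $B_\rho(x_1)$.
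\item[(b)] Let $\Pi$ be an open half-space and $v\in C(B_2)$. If $v\le0$ in $B_2\setminus\Pi$ and $M^-v\le1$ in $B_2\cap\{v>0\}$, then $v\le C\dist(\cdot,\Pi^c)^{s/2}$ in $B_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a smooth $\eta$ with $0\le\eta\le1$, $\eta(0)=0$, and $\eta=1$ outside $B_{1/2}$.

(a) If $v(x_1)>0$, then $v-\eta((\cdot-x_1)/\rho)$ has a positive global maximum at a point of $B_{\rho/2}(x_1)\cap\{v>0\}$. Testing there gives $-C\rho^{-2s}\le-\kappa$. For the second claim, apply the first one to $(2\pm v)/3$.

(b) Let $d=\dist(\cdot,\Pi^c)$, and let $x_1\in B_1$ with $d(x_1)\le1$. For $t>0$, $(-\Delta)^s_\R t_+^{s/2}$ is a positive multiple of $t^{-3s/2}$. By \eqref{1D}, if $C$ is large then $\phi=\eta(\cdot-x_1)+Cd^{s/2}$ satisfies $M^-\phi>1$ in $B_{1/2}(x_1)\cap\Pi$. So $v-\phi$ has no positive maximum, and $v(x_1)\le Cd(x_1)^{s/2}$.
\end{proof}

\begin{lemma}\label{lem:global}
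Let $L$ be as above and $\kappa\in\R$. Let $W\in C(\Rn)$ satisfy $|W|\le C(1+|x|)^\beta$ and $\min\{L^\flat W+\kappa,W\}=0$ in $\Rn$. If $x_1\in\partial\{W>0\}$, then $W=\Psi_b(\cdot-x_1)$ for some $b$.
\end{lemma}

\begin{proof}
By \eqref{scaling} we may assume $x_1=0$. For $R\ge1$, the function $W_R=R^{-\beta}W(R\,\cdot)$ has the same growth, and solves the same problem with another constant $\kappa_R$. Since $\{W_R>0\}$ meets $B_{1/2}$, Lemma \ref{lem:barrier}(a) applied to $W_R\chi_{B_4}$ gives $|\kappa_R|\le C$.

Let $\phi_R$ solve $L\phi_R=\ell(T_4W_R)+\kappa_R$ in $B_2$, with $\phi_R=0$ outside. It is bounded in $L^\infty(\Rn)\cap C^3(B_1)$ uniformly in $R$, and $W_R\chi_{B_4}+\phi_R$ solves the obstacle problem for $L$ in $B_1$ with obstacle $\phi_R$. Applying (K5) and scaling back, we find $b_R$ with
\[
|W-\Psi_{b_R}|\le CR^{\beta-\beta'}|x|^{\beta'}\quad\text{in }B_{R/4}.
\]
We conclude by letting $R\to\infty$.
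\end{proof}

\section{Expansion at free boundary points}\label{sec:expansion}

We first remove the obstacle. Assume $x_0=0$, and let $w=\chi\,(u-\varphi)$, where $0\le\chi\in C_c^\infty(B_1)$ equals $1$ near $0$. The function $v=u-w$ is bounded and equals $\varphi$ near $0$. Hence $\bL v$ is $C^1$ near $0$, and it is $C^\infty$ there if $\varphi$ is. It is analytic if $\varphi$ and $\bK$ are. Indeed, if $\eta$ is a cutoff with small support and $\eta=1$ near $0$, a change of variables gives
\[
\bL v(x)=\pv\int_{\Rn}\big(v(x)-v(y+\eta(y)x)\big)\,\bK\big(y+(\eta(y)-1)x\big)\,\big(1+x\cdot\nabla\eta(y)\big)\,dy,
\]
and the right-hand side extends holomorphically to small complex $x$.

Set $G(x,p)=F(x,p+\bL v(x))$. A dilation replaces $G$ by $\rho^{2s}G(\rho x,\rho^{-2s}p)$ and preserves \eqref{ell}. So we may assume that
\begin{equation}\label{w}
0\le w\in C_c(\Rn),\qquad\min\{G(x,\bL w),\,w\}=0\ \text{ in }B_1,\qquad0\in\Gamma:=\partial\{w>0\}\cap B_{1/2}.
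\end{equation}
Here $G$ is continuous, satisfies \eqref{ell}, and near $(0,\bL w(0))$ has the regularity assumed on $F$. We keep this setting for the rest of the paper. In this section we prove the following.

\begin{proposition}\label{prop:expansion}
There are $\delta,C_*>0$ and a bounded continuous map $b:\Gamma\cap B_\delta\to\Rn$ such that
\[
\big|w(z+x)-\Psi_{b(z)}(x)\big|\le C_*|x|^\beta\qquad\text{for all }z\in\Gamma\cap B_\delta,\ x\in\Rn .
\]
\end{proposition}

\subsection{Decay beyond the order of the equation}

For $z\in\Gamma$ and $r>0$, let
\[
p_r(z):=-\int_{\{|y|>r\}}w(z+y)\bK(y)\,dy .
\]
The next lemma does not use the differentiability of $G$. Its first assertion is an instance of \cite[Lemma 3.3]{CS09}.

\begin{lemma}\label{lem:small}
The integral $p_0:=\bL w(0)=-\int w\,\bK$ converges absolutely, and $G(0,p_0)=0$. Moreover,
\[
r^{-2s}\|w\|_{L^\infty(B_r(z))}+\|p_r(z)-p_0\|\longrightarrow0\qquad\text{as }(z,r)\to(0,0),\ z\in\Gamma .
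\]
\end{lemma}

\begin{proof}
The zero function touches $w$ from below at $z$, so $G(z,p_r(z))\ge0$ for $r<1/2$. Comparing $p_r(z)$ with $p_\rho(z)$ through \eqref{ell} and letting $r\to0$, we get
\begin{equation}\label{dini}
\lambda\int_{B_\rho}\frac{w(z+y)}{|y|^{n+2s}}\,dy\le G(z,p_\rho(z)).
\end{equation}
Thus $p_0$ is well defined and $G(0,p_0)\ge0$. Let
\[
t_r(z):=\int_{\Rn}\frac{w(z+y)}{|y|^{n+2s}}\min\Big\{1,\frac r{|y|}\Big\}dy .
\]
In $B_{r/2}(z)$ we have $\|\bL(w\chi_{B_r(z)^c})-p_r(z)\|\le Ct_r(z)$. By \eqref{ell}, it follows that
\begin{equation}\label{sub}
M^-(w\chi_{B_r(z)})\le-G(x,p_r(z))+Ct_r(z)\qquad\text{in }B_{r/2}(z)\cap\{w>0\}.
\end{equation}
At the zeros of $w$ the left-hand side is nonpositive. Hence (K2) gives
\begin{equation}\label{sup}
r^{-2s}\|w\|_{L^\infty(B_{r/4}(z))}\le Ct_r(z)+C\sup_{x\in B_{r/2}(z)}G(x,p_r(z))_- .
\end{equation}

Take first $z=0$. By dominated convergence $t_r(0)\to0$, so $\|w\|_{L^\infty(B_r)}=o(r^{2s})$. If $G(0,p_0)$ were positive, \eqref{sub} and Lemma \ref{lem:barrier}(a) would give $w=0$ in $B_{r/4}$ for small $r$. This contradicts $0\in\Gamma$, and therefore $G(0,p_0)=0$.

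For fixed $\rho$, the map $z\mapsto p_\rho(z)$ is continuous. So \eqref{dini} yields
\[
\limsup_{\Gamma\ni z\to0}\ \lambda\int_{B_\rho}\frac{w(z+y)}{|y|^{n+2s}}\,dy\le G(0,p_\rho(0)),
\]
and the right-hand side tends to $G(0,p_0)=0$ as $\rho\to0$. Splitting the integrals at $|y|=\rho$, we deduce that $t_r(z)\to0$ and $p_r(z)\to p_0$ as $(z,r)\to(0,0)$. Now \eqref{sup} finishes the proof.
\end{proof}

\subsection{Linearization}

From now on,
\[
\ell_0:=D_pG(0,p_0),\qquad L:=\ell_0\circ\bL .
\]
Note that $\ell_0\in\cE$, by \eqref{ell}.

\begin{definition}
A \emph{$\delta$-rescaling} of $G$ is a function of the form
\[
H(x,p)=\eps^{-1}G(z+rx,\ q+\eps p),\qquad r,\eps>0,\qquad|z|+\|q-p_0\|+\eps+\frac r\eps\le\delta .
\]
\end{definition}

Rescalings satisfy \eqref{ell}. Since $G$ is $C^1$ near $(0,p_0)$,
\begin{equation}\label{lin}
H(x,p)-H(0,0)\longrightarrow\ell_0(p)\quad\text{as }\delta\to0,\text{ uniformly for bounded }(x,p).
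\end{equation}

\begin{lemma}\label{lem:stability}
Let $v$ and $v_m$ be bounded in absolute value by $C_0(1+|x|)^{\beta'}$.
\begin{itemize}
\item[(a)] Let $R\ge2$, let $H$ be a $\delta$-rescaling with $\delta$ small depending on $R$ and $C_0$, and let $\kappa=H(0,0)$. In any open subset of $B_{R/2}$, and for any continuous $g$,
\begin{align*}
H(x,\Lb v)\le g\quad&\Longrightarrow\quad M^-(v\chi_{B_R})\le g-\kappa+C,\\
H(x,\Lb v)\ge0\quad&\Longrightarrow\quad M^+(v\chi_{B_R})\ge-\kappa-C,
\end{align*}
where $C$ depends on $R$ and $C_0$ but not on $H$.
\item[(b)] Let $H_m$ be $\delta_m$-rescalings with $\delta_m\to0$ and $H_m(0,0)\to\kappa\in\R$. Let $v_m\to v$ weakly-$*$ in $L^\infty_{\rm loc}(\Rn)$ and locally uniformly in an open set $U$. If $H_m(x,\Lb v_m)\le0$ in each $U'\Subset U$ for $m$ large, then $L^\flat v+\kappa\le0$ in $U$. The same holds with both inequalities reversed.
\end{itemize}
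\end{lemma}

\begin{proof}
(a) By \eqref{lin}, $|H(x,T_Rv(x))-\kappa|\le C$ in $B_{R/2}$. Now use \eqref{Lflat} and \eqref{ell}.

(b) Let $\phi$ touch $v$ strictly at $x\in U$. Vertical translates of $\phi$ touch $v_m$ at points $x_m\to x$, in a fixed neighbourhood of $x$. The corresponding values $P_m\in X$ of $\Lb$ are bounded, and $\ell_0(P_m)$ converges to the value of $L^\flat$ associated with $\phi$ and $v$. By \eqref{lin}, $H_m(x_m,P_m)=\kappa+\ell_0(P_m)+o(1)$.
\end{proof}

We next write the equation obtained by subtracting a profile. Given $z\in\Gamma$, $r,A>0$, $c\ge0$, and $e\in\Sn$, set $\eps=Ar^{-2s}$ and
\begin{equation}\label{vH}
v=\frac{w(z+r\,\cdot)}A-\Psi_{ce},\qquad H(x,p)=\eps^{-1}G\big(z+rx,\ p_r(z)+\eps c\,\mathbf a(e)+\eps p\big).
\end{equation}
We have $\bL w(z+rx)=p_r(z)+\eps\Lb(v+\Psi_{ce})(x)$. Hence \eqref{w}, \eqref{profile}, and \eqref{ell} give, in $B_{1/(2r)}$,
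\begin{equation}\label{eqv}
\left\{\begin{aligned}
H(x,\Lb v)&\ge0&&\text{in }\{x\cdot e>0\},\text{ and everywhere if }c=0,\\
H(x,\Lb v)&\le-c_0\,c\,(x\cdot e)_-^{1-s}&&\text{in }\{v+\Psi_{ce}>0\}\supset\{v>0\}.
\end{aligned}\right.
\end{equation}
By Lemma \ref{lem:small}, for any $\delta>0$ this $H$ is a $\delta$-rescaling once $|z|$, $\eps$, $r/\eps$, and $\eps c$ are small enough.

\subsection{The blow-up argument}

\begin{proof}[Proof of Proposition \ref{prop:expansion}]
Let $E(z,\rho)=\min_b\|w(z+\cdot)-\Psi_b\|_{L^\infty(B_\rho)}$. It suffices to show that
\begin{equation}\label{goal}
E(z,\rho)\le C\rho^\beta\qquad\text{for all }\rho>0\text{ and all }z\in\Gamma\text{ near }0 .
\end{equation}
Indeed, by \eqref{bilip} the minimizers at scales $\rho$ and $2\rho$ then differ by at most $C\rho^\alpha$. Summing over dyadic scales gives a bounded limit $b(z)$ and the stated estimate. Up to a constant factor, $b(z)$ is the uniform limit of $\rho^{-1-s}\int_{\Sn}w(z+\rho\theta)\theta\,d\theta$ as $\rho\to0$, so it is continuous.

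\smallskip
\emph{Step 1: choice of the scales.} If \eqref{goal} fails, there are $z_m\in\Gamma$ with $z_m\to0$ and $\sup_\rho\rho^{-\beta}E(z_m,\rho)>m$. Choose $\tau_m>0$ so small that
\[
\theta_m:=\sup_{\rho>0}\frac{E(z_m,\rho)}{\rho^\beta+\tau_m\rho^{2s}}>m .
\]
By Lemma \ref{lem:small}, $\theta_m$ is finite for $m$ large. Pick $r_m$ at which the quotient is at least $\theta_m/2$, and set
\[
A_m=E(z_m,r_m),\qquad\eps_m=A_mr_m^{-2s},\qquad w_m=w(z_m+r_m\,\cdot)/A_m .
\]
Since $mr_m^\beta/2\le A_m\le\|w\|_{L^\infty(B_{r_m}(z_m))}$, we have $r_m\to0$, and then $\eps_m\to0$ by Lemma \ref{lem:small}. Also, $r_m/\eps_m\le2r_m^{1+2s-\beta}/m\to0$. By construction,
\begin{equation}\label{dist}
\min_b\|w_m-\Psi_b\|_{L^\infty(B_1)}=1,\qquad\min_b\|w_m-\Psi_b\|_{L^\infty(B_\rho)}\le2\max\{\rho^\beta,\rho^{2s}\}\quad\text{for }\rho>0 .
\end{equation}
Let $b_{m,\rho}$ be a minimizer in $B_\rho$. Write $b_m=b_{m,1}=c_me_m$ and $v_m=w_m-\Psi_{b_m}$. A dyadic sum gives $|b_{m,\rho}-b_m|\le C\rho^\alpha$ for $\rho\ge1$, and hence
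\[
|v_m|\le C(1+|x|)^\beta\quad\text{in }\Rn .
\]
Finally, $\eps_mc_m\le\eps_m+r_m^{-2s}\|w\|_{L^\infty(B_{r_m}(z_m))}\to0$. We pass to subsequences freely, and distinguish two cases.

\smallskip
\emph{Step 2: the sequence $c_m$ is bounded.} Then $|w_m|\le C(1+|x|)^\beta$. By \eqref{eqv} with $c=0$,
\[
\min\{H_m(x,\Lb w_m),\,w_m\}=0\quad\text{in }B_{1/(2r_m)},
\]
where $H_m$ are $\delta_m$-rescalings with $\delta_m\to0$. Apply Lemmas \ref{lem:stability}(a) and \ref{lem:barrier}(a). They show that $\kappa_m=H_m(0,0)$ is bounded below, because $w_m$ is a supersolution, and bounded above, because $\{w_m>0\}$ meets $B_{1/2}$.

Since $w_m\ge0$, we get $M^-(w_m\chi_{B_R})\le C_R$ and $M^+(w_m\chi_{B_R})\ge-C_R$ in all of $B_{R/2}$. By (K1) and Lemma \ref{lem:stability}(b), $w_m\to W$ locally uniformly in $\Rn$, $\kappa_m\to\kappa$, and $\min\{L^\flat W+\kappa,W\}=0$. We have $W(0)=0$, and by \eqref{dist} the function $W$ is none of the $\Psi_b$; in particular $W\not\equiv0$. So Lemma \ref{lem:global} gives
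\[
W=c\,(x\cdot e-t)_+^{1+s}\qquad\text{with }c>0,\ t>0 .
\]
Let $\rho=\min\{t/2,1\}$. By Lemma \ref{lem:profile}, $L^\flat W+\kappa=c\,\ell_0(\mathbf m(e))(t-x\cdot e)_+^{1-s}\ge2\kappa'$ in $B_\rho$, for some $\kappa'>0$. Moreover, $\Lb(w_m\chi_{B_\rho^c})\to\Lb W$ uniformly in $B_{\rho/2}$. By \eqref{lin} and \eqref{ell}, for $m$ large,
\[
M^-(w_m\chi_{B_\rho})\le-\kappa'\quad\text{in }B_{\rho/2}\cap\{w_m>0\}.
\]
As $w_m\to0$ uniformly in $B_\rho$, Lemma \ref{lem:barrier}(a) gives $w_m=0$ in $B_{\rho/4}$. This contradicts $z_m\in\Gamma$.

\smallskip
\emph{Step 3: $c_m\to\infty$.} Assume $e_m\to e$. Now $v_m$ satisfies \eqref{eqv} with $c_m$, $e_m$, and $\delta_m$-rescalings $H_m$, where $\delta_m\to0$. On each compact subset of $\{x\cdot e>0\}$ we have $w_m>0$ for $m$ large, and thus $H_m(x,\Lb v_m)=0$. As before, it follows that $H_m(0,0)$ is bounded and that the $v_m$ are equicontinuous on such sets.

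Fix $R\ge1$ and $\sigma\in(0,1)$. By \eqref{eqv} and Lemma \ref{lem:stability}(a), for $m$ large the truncation $\bar v_m=v_m\chi_{B_{8R}}$ satisfies
\begin{align*}
M^-\bar v_m&\le C_R-c_0c_m(x\cdot e_m)_-^{1-s}&&\text{in }B_{4R}\cap\{v_m>0\},\\
M^-(-\bar v_m)&\le C_R&&\text{in }B_{4R}\cap\{x\cdot e_m>0\}.
\end{align*}
Since $c_m\to\infty$, Lemma \ref{lem:barrier}(a) gives $v_m\le0$ in $B_{2R}\cap\{x\cdot e_m\le-\sigma\}$ for $m$ large. On the other hand, $v_m=w_m\ge0$ in $\{x\cdot e_m\le0\}$. Lemma \ref{lem:barrier}(b), rescaled and applied to $\pm\bar v_m$, yields
\[
-C_R(x\cdot e_m)_+^{s/2}\le v_m\le C_R(x\cdot e_m+\sigma)_+^{s/2}\quad\text{in }B_R,
\]
with $C_R$ independent of $\sigma$. Therefore $v_m\to v$ locally uniformly in $\Rn$, with $v=0$ in $\{x\cdot e\le0\}$ and $L^\flat v$ constant in $\{x\cdot e>0\}$. By (K4),
\[
v=(a_0+a\cdot x)(x\cdot e)_+^s .
\]

By \eqref{tangent}, and because $c_m\to\infty$,
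\begin{equation}\label{tanlim}
\Psi_{b_m+h}-\Psi_{b_m}\longrightarrow(S_eh\cdot x)(x\cdot e)_+^s\quad\text{uniformly for bounded $x$ and $h$.}
\end{equation}
Fix $\rho<1$. By \eqref{bilip} and \eqref{dist}, $b_{m,\rho}-b_m$ is bounded in $m$. Passing to the limit in \eqref{dist}, we find $a_\rho\in\Rn$ with
\[
|a_0+a_\rho\cdot x|\,(x\cdot e)_+^s\le2\rho^{2s}\quad\text{in }B_\rho .
\]
Evaluating at $\rho e/2$ and $\rho e/4$ gives $|a_0|\le C\rho^s$. Hence $a_0=0$. But then \eqref{tanlim} with $h=S_e^{-1}a$ shows that $\|w_m-\Psi_{b_m+h}\|_{L^\infty(B_1)}\to0$. This contradicts \eqref{dist}, and \eqref{goal} is proved.
\end{proof}

\section{Optimal regularity and \texorpdfstring{$C^{1,\alpha}$}{C1,alpha} free boundaries}\label{sec:optimal}

To pass from Proposition \ref{prop:expansion} to Theorem \ref{thm:main}, we need estimates inside $\{w>0\}$. They come from the following variant of the small perturbation theorems of \cite{Sav,Yu}.

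\begin{proposition}\label{prop:interior}
There are $\delta_0,C>0$ with the following property. Let $H$ be a $\delta_0$-rescaling, $|x_1|\le1$, and $|v|\le(1+|x|)^{\beta'}$ in $\Rn$. If $H(x,\Lb v)=0$ in $B_{1/4}(x_1)$, then $\|v\|_{C^\beta(B_{1/8}(x_1))}\le C$.
\end{proposition}

\begin{proof}
Let $H$ have parameters $(z,r,\eps,q)$, and let $l$ be affine. By \eqref{scaling} and Lemma \ref{lem:profile}, the function $A^{-1}(v-l)(x_2+\rho\,\cdot)$ solves an equation of the same type, with parameters
\begin{equation}\label{param}
\big(z+rx_2,\ \rho r,\ A\rho^{-2s}\eps,\ q+\eps\tilde q\big).
\end{equation}
Here $\|\tilde q\|$ is bounded in terms of $\rho$, $|x_2|$, and the coefficients of $l$. Recentring at an arbitrary $x_2\in B_{1/8}(x_1)$, we are reduced to the following statement: if the equation holds in $B_1$, then $|v-l|\le C|x|^\beta$ in $B_1$ for some affine $l$ with bounded coefficients.

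We claim that there are $\rho\in(0,1)$, $C_1$, and $\delta_1>0$ such that, if $H$ is a $\delta_1$-rescaling, then some affine $l$ with coefficients bounded by $C_1$ satisfies
\begin{equation}\label{onestep}
\rho^{-\beta}|v-l|(\rho x)\le(1+|x|)^{\beta'}\quad\text{in }\Rn .
\end{equation}
Consider any sequence of solutions $v_m$ with $\delta_m\to0$. By Lemmas \ref{lem:stability} and \ref{lem:barrier}(a) and by (K1), a subsequence converges weakly-$*$ in $L^\infty_{\rm loc}(\Rn)$, and locally uniformly in $B_1$, to a solution of $L^\flat v+\kappa=0$ in $B_1$ with $|\kappa|\le C$. By (K3), $\|v\|_{C^2(B_{1/2})}\le C_1$. Let $l$ be the first order Taylor polynomial of $v$ at $0$. Since $1<\beta'<2$,
\[
|v_m-l|\le C_2|x|^{\beta'}+o(1)\quad\text{uniformly in }\Rn,
\]
where $C_1$ and $C_2$ do not depend on the sequence. If $C_2\rho^{\beta'-\beta}\le1/2$, then \eqref{onestep} holds for $v_m$ when $m$ is large. The claim follows by contradiction.

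Now set $v_0=v$ and $v_{k+1}=\rho^{-\beta}(v_k-l_k)(\rho\,\cdot)$, with $l_k$ given by the claim. By \eqref{param}, the parameters at step $k$ are $(z,\rho^kr,\rho^{k\gamma}\eps,q_k)$, with $\|q_k-q\|\le C\eps$. Since $0<\gamma<1$, these define $\delta_1$-rescalings for all $k$, provided $\delta_0$ is small. The series $l=\sum_k\rho^{k\beta}l_k(\rho^{-k}\,\cdot)$ converges because $\beta>1$, and it satisfies $|v-l|\le C|x|^\beta$.
\end{proof}

When $b(z)\ne0$ we write $e(z)=b(z)/|b(z)|$. We will use \eqref{vH} with
\begin{equation}\label{choice}
A=C_*r^\beta,\qquad c=|b(z)|\,r^{-\alpha}/C_*,\qquad e=e(z).
\end{equation}
Then $|v|\le|x|^\beta$ by Proposition \ref{prop:expansion}. Also $\eps=C_*r^\gamma$ and $\eps c=|b(z)|r^{1-s}$, so $H$ is a $\delta$-rescaling with $\delta\to0$ as $(z,r)\to(0,0)$.

\begin{lemma}\label{lem:cones}
There is $N$ such that, if $z\in\Gamma$ and $x\ne0$ are small and $|b(z)|\ge N|x|^\alpha$, then
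\[
w(z+x)>0\ \text{ if }\ x\cdot e(z)\ge|x|/4,\qquad w(z+x)=0\ \text{ if }\ x\cdot e(z)\le-|x|/4 .
\]
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{prop:expansion}. For the second, use \eqref{choice} with $r=|x|$, so that $c\ge N/C_*$. The first line of \eqref{eqv}, with Lemmas \ref{lem:stability}(a) and \ref{lem:barrier}(a), gives $H(0,0)\ge-C$. The second line then gives
\[
M^-(v\chi_{B_4})\le C-c_0\,c\,8^{s-1}\quad\text{in }B_{1/8}(x/r)\cap\{v>0\}.
\]
If $N$ is large, Lemma \ref{lem:barrier}(a) yields $v(x/r)\le0$, that is, $w(z+x)=0$.
\end{proof}

\begin{lemma}\label{lem:whitney}
Let $x\in\{w>0\}$ be small, let $z\in\Gamma$ be a nearest point to $x$, and let $d=|x-z|$. If $|b(z)|\ge2Nd^\alpha$, then $(x-z)\cdot e(z)\ge d/4$, and we set $\Psi=\Psi_{b(z)}(\cdot-z)$. Otherwise we set $\Psi=0$. In both cases,
\begin{equation}\label{whitney}
\|(w-\Psi)(x+d\,\cdot)\|_{C^\beta(B_{1/8})}\le Cd^\beta .
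\end{equation}
\end{lemma}

\begin{proof}
Note that $w>0$ in $B_d(x)$. In the first case, if $(x-z)\cdot e(z)<d/4$, Lemma \ref{lem:cones} would give $w(x-\frac34d\,e(z))=0$, which is impossible. Hence, with the choice \eqref{choice} and $r=d$, \eqref{eqv} gives $H(\cdot,\Lb v)=0$ in $B_{1/4}((x-z)/d)$, and Proposition \ref{prop:interior} applies. In the second case, argue in the same way with $c=0$ and $A=(C_*+2N)d^\beta$.
\end{proof}

Near a regular point we obtain a more precise description, which will also be the starting point of Section \ref{sec:final}.

\begin{proposition}\label{prop:U}
Assume that $b(0)=ce_n$ with $c>0$. Then, near $0$, the set $\Omega=\{w>0\}$ is the epigraph of a $C^{1,\alpha}$ function, and $U=w^{1/(1+s)}$ is of class $C^{1+\alpha}$ in $\overline\Omega$. Moreover, $\nabla U(0)=c^{1/(1+s)}e_n$ and
\begin{equation}\label{Uint}
[\nabla U]_{C^{s+\alpha}(B_{d/8}(x))}\le Cd^{-s},\qquad d=\dist(x,\Gamma),\quad x\in\Omega\text{ near }0 .
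\end{equation}
\end{proposition}

\begin{proof}
We work so close to $0$ that $b(z)$ is close to $ce_n$. By Lemma \ref{lem:cones}, for $z\in\Gamma$ and small $x$ we have $w(z+x)>0$ if $x_n>|x|/2$, and $w(z+x)=0$ if $x_n<-|x|/2$. So $\Omega$ is a Lipschitz epigraph near $0$.

Let $\nu(z)=|b(z)|^{1/(1+s)}e(z)$ and $l_z(y)=\nu(z)\cdot(y-z)$, so that $\Psi_{b(z)}(\cdot-z)=(l_z)_+^{1+s}$. Take $z,z'\in\Gamma$ and $r=|z-z'|$. In the ball $B_r(z+3re(z))$, both $l_z$ and $l_{z'}$ are comparable to $r$, and $|l_z^{1+s}-l_{z'}^{1+s}|\le Cr^\beta$ by Proposition \ref{prop:expansion}. Thus $|l_z-l_{z'}|\le Cr^{1+\alpha}$ in that ball. Since these functions are affine,
\[
|\nu(z)-\nu(z')|\le Cr^\alpha,\qquad|\nu(z)\cdot(z'-z)|\le Cr^{1+\alpha}.
\]
This shows that $\Gamma$ is $C^{1,\alpha}$.

For $x\in\Omega$ near $0$ we are in the first case of Lemma \ref{lem:whitney}, and $l_z$ is comparable to $d$ in $B_{d/8}(x)$. Taking $(1+s)$-th roots in \eqref{whitney}, we get
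\[
\|(U-l_z)(x+d\,\cdot)\|_{C^\beta(B_{1/8})}\le Cd^{1+\alpha}.
\]
This gives \eqref{Uint}, as well as $|\nabla U(x)-\nu(z)|\le Cd^\alpha$ and $[\nabla U]_{C^\alpha(B_{d/8}(x))}\le C$. Together with $\nu\in C^\alpha$, these bounds imply that $\nabla U$ is $C^\alpha$ up to $\Gamma$, where it equals $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (ii) is Proposition \ref{prop:expansion}, and (iii) follows from Proposition \ref{prop:U} after a rotation.

For (i), let $d(x)=\dist(x,\{w=0\})$. Near $0$ we have $w\le Cd^{1+s}$, so $w$ is differentiable on $\{w=0\}$ with $\nabla w=0$. If $d(x)>0$, Lemma \ref{lem:whitney} gives
\[
|\nabla w(x)|\le Cd(x)^s,\qquad[\nabla w]_{C^s(B_{d(x)/8}(x))}\le C .
\]
Given $x$ and $x'$, use the second bound if $8|x-x'|<\max\{d(x),d(x')\}$, and the first one otherwise. In both cases $|\nabla w(x)-\nabla w(x')|\le C|x-x'|^s$.
\end{proof}

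\section{Nonlocal operators in hodograph coordinates}\label{sec:hodograph}

The estimates of Proposition \ref{prop:U} suggest the following space. Let $Y$ consist of the functions on $\overline{\Rn_+}$ for which
\[
\|\psi\|_Y:=\|\psi\|_{C^{1+\alpha}(\overline{\Rn_+})}+\sup_{y\in\Rn_+}y_n^s\,[\nabla\psi]_{C^{s+\alpha}(B_{y_n/2}(y))}<\infty .
\]
Replacing $y_n/2$ by a smaller fixed multiple of $y_n$ gives an equivalent norm. We extend the elements of $Y$ to $\Rn$ by a fixed linear operator that is bounded in $C^{1+\alpha}$. Then, for $x\in\Rn_+$ and $z\in\Rn$,
\begin{equation}\label{omega}
|\nabla\psi(z)-\nabla\psi(x)|\le C\|\psi\|_Y\,\omega_x(|z-x|),\qquad\omega_x(t):=\frac{t^{s+\alpha}}{(x_n+t)^s}.
\end{equation}
The function $\omega_x$ is increasing, and $\omega_x(t)\le t^\alpha$.

Fix $\zeta\in C_c^\infty(B_8)$ with $\zeta=1$ in $B_5$, and let
\[
f(y):=\zeta(y)\,(y_n)_+^{1+s}.
\]
Then $f\in C^{1+s}(\Rn)$, and the vanishing of $\nabla f$ at the boundary exactly compensates the weight in $\omega_x$:
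\begin{equation}\label{comp}
\omega_x(t)\,\|\nabla f\|_{L^\infty(B_t(x))}\le Ct^{s+\alpha}.
\end{equation}
Let $\rho_0>0$ be such that $|D\psi|\le1/2$ in $\Rn$ whenever $\psi\in Y^n$ and $\|\psi\|_Y\le\rho_0$. For such $\psi$, the map $\Theta=\mathrm{id}+\psi$ is a diffeomorphism of $\Rn$, and we define
\[
\bN(\psi):=\big(\bL(f\circ\Theta^{-1})\big)\circ\Theta\quad\text{in }B_2^+ .
\]
This depends only on the values of $\psi$ in $\Rn_+$.

\begin{proposition}\label{prop:N}
The map $\bN$ is $C^\infty$ from $\{\|\psi\|_Y<\rho_0\}$ to $C^\gamma(B_2^+;X)$, and it is analytic if $\bK$ is. Moreover,
\begin{equation}\label{DN}
D\bN(0)\psi=-\bL(\psi\cdot\nabla f)+\psi\cdot\nabla\bL f .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the kernels.} A change of variables gives
\[
\bN(\psi)(y)=\pv\int_{\Rn}\big(f(y)-f(z)\big)\,\bK\big(\Theta(z)-\Theta(y)\big)\det D\Theta(z)\,dz .
\]
The principal value may be taken over sets that are symmetric about $y$. Indeed, the sets $\{|\Theta(z)-\Theta(y)|<t\}$ and $\{|D\Theta(y)(z-y)|<t\}$ differ by a set of measure at most $Ct^n\omega_y(t)$, whose contribution is $O(t^\gamma)$ by \eqref{comp}.

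Fix $j\ge0$ and $\psi'\in Y^n$ with $\|\psi'\|_Y\le\rho_0$. For vectors $a,a'$ and matrices $B,B'$, let
\[
\mathcal Q(a,a';B,B'):=\partial_\sigma^j\big|_{\sigma=0}\big[\bK(a+\sigma a')\det(B+\sigma B')\big].
\]
This is even and homogeneous of degree $-n-2s$ in $(a,a')$. Given $\xi\ne0$, consider the convex set
\[
|a-\xi|\le\tfrac12|\xi|,\qquad|a'|\le\tfrac12|\xi|,\qquad|B-\mathrm{Id}|\le\tfrac12,\qquad|B'|\le\tfrac12 .
\]
On it, any derivative of $\mathcal Q$ of total order at most two, and of order $i$ in $(a,a')$, is bounded by $m_j|\xi|^{-n-2s-i}$ for some constant $m_j$. If $\bK$ is analytic, Cauchy's estimates give $m_j\le C^{j+1}j!$. All other constants in this proof are independent of $j$.

Let $\Xi=(\Theta,\psi')$, and define a kernel and its frozen version by
\[
Q(y,z):=\mathcal Q\big(\Xi(z)-\Xi(y);D\Xi(z)\big),\qquad Q_x(\xi):=\mathcal Q\big(D\Xi(x)\xi;D\Xi(x)\big).
\]
Then $Q_x$ satisfies \eqref{K}, and $\|Q_x\|_{C^1(\Sn)}\le Cm_j$. By \eqref{omega}, $\|Q(y,z)-Q_y(z-y)\|\le Cm_j\,\omega_y(|z-y|)\,|z-y|^{-n-2s}$. With \eqref{comp}, this gives
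\begin{equation}\label{near}
|f(y)-f(z)|\,\big\|Q(y,z)-Q_y(z-y)\big\|\le Cm_j|z-y|^{\gamma-n}.
\end{equation}
Set
\[
I_j(y):=\pv\int_{\Rn}\big(f(y)-f(z)\big)Q(y,z)\,dz .
\]
Use \eqref{near}, the evenness of $Q_y$, and $f\in C^{1+s}(\Rn)$. After symmetrization in $z-y$, the integrand is dominated by $Cm_j\min\{|z-y|^{1-s-n},|z-y|^{-n-2s}\}$. So $\|I_j\|_{L^\infty(B_2^+)}\le Cm_j$, and we may differentiate under the integral sign to get $I_j(y)=\partial_\sigma^j|_{\sigma=0}\bN(\psi+\sigma\psi')(y)$.

\smallskip
\emph{Step 2: the H\"older estimate.} We claim that
\begin{equation}\label{Ij}
\|I_j\|_{C^\gamma(B_2^+)}\le Cm_j .
\end{equation}
Fix $x,x'\in B_2^+$ and let $\rho=|x-x'|$. We freeze the kernel at the single point $x$, and write $I_j=J+E$, where
\[
J(y)=\pv\int\big(f(y)-f(z)\big)Q_x(z-y)\,dz,\qquad E(y)=\pv\int\big(f(y)-f(z)\big)Z(y,z)\,dz,
\]
and $Z(y,z)=Q(y,z)-Q_x(z-y)$.

Apply \eqref{profile} to the kernel $Q_x$. It shows that, in $B_2^+$ and up to an additive constant,
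\[
J(y)=\int_{\Rn\setminus B_5}(1-\zeta(z))(z_n)_+^{1+s}\big(Q_x(z-y)-Q_x(z)\big)\,dz .
\]
Hence $\|J(x)-J(x')\|\le Cm_j\rho$.

We split the integrals $E(x)$ and $E(x')$ according to whether $z\in B_{2\rho}(x)$ or not. Let first $t=|z-x|\ge2\rho$, and let $y$ lie on the segment $[x,x']$. By \eqref{omega},
\[
t^{-1}\big|\Xi(z)-\Xi(y)-D\Xi(x)(z-y)\big|+|D\Xi(z)-D\Xi(x)|+|D\Xi(y)-D\Xi(x)|\le C\omega_x(t).
\]
Therefore $\|Z(y,z)\|+t\|\nabla_yZ(y,z)\|\le Cm_j\,\omega_x(t)\,t^{-n-2s}$, and \eqref{comp} yields
\[
\big\|\nabla_y\big[(f(y)-f(z))Z(y,z)\big]\big\|\le Cm_j\,t^{\alpha-s-n}.
\]
Since $\alpha<s$, this region contributes at most $Cm_j\rho^{1+\alpha-s}=Cm_j\rho^\gamma$ to $E(x)-E(x')$.

By \eqref{near}, the ball $B_{2\rho}(x)$ contributes at most $Cm_j\rho^\gamma$ to $E(x)$. For $E(x')$ we write
\[
Z(x',z)=\big[Q(x',z)-Q_{x'}(z-x')\big]+(Q_{x'}-Q_x)(z-x').
\]
The first term is again handled by \eqref{near}. The second one is an even kernel, bounded by $Cm_j\,\omega_x(\rho)|z-x'|^{-n-2s}$. In $B_\rho(x')$ we symmetrize and use $f\in C^{1+s}$, which gives $Cm_j\,\omega_x(\rho)\rho^{1-s}\le Cm_j\rho^\gamma$. In $B_{2\rho}(x)\setminus B_\rho(x')$ we use \eqref{comp}, which gives $Cm_j\rho^{s+\alpha}\rho^{1-2s}=Cm_j\rho^\gamma$. This proves \eqref{Ij}.

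\smallskip
\emph{Step 3: conclusion.} Each $I_j=I_j(\psi,\psi')$ is a homogeneous polynomial of degree $j$ in $\psi'$. If $\psi$ and $\psi+\psi'$ lie in the ball of radius $\rho_0$, Taylor's formula with integral remainder and \eqref{Ij} give
\[
\Big\|\bN(\psi+\psi')-\sum_{i<j}\frac{I_i(\psi,\psi')}{i!}\Big\|_{C^\gamma(B_2^+)}\le\frac{Cm_j}{j!}\Big(\frac{\|\psi'\|_Y}{\rho_0}\Big)^j .
\]
These expansions are uniform in $\psi$, so $\bN$ is $C^\infty$ by the converse of Taylor's theorem. If $m_j\le C^{j+1}j!$, the series converges for small $\psi'$, and $\bN$ is analytic.

Finally, $D\bN(0)\psi$ evaluated at $y$ equals
\[
\pv\int\big(f(y)-f(z)\big)\operatorname{div}_z\big[(\psi(z)-\psi(y))\bK(z-y)\big]dz=\pv\int\nabla f(z)\cdot\big(\psi(z)-\psi(y)\big)\bK(z-y)\,dz .
\]
In this integration by parts, the leading term on $\partial B_t(y)$ is odd and the rest is $o(1)$ as $t\to0$. Writing
\[
\nabla f(z)\cdot(\psi(z)-\psi(y))=(\psi\cdot\nabla f)(z)-(\psi\cdot\nabla f)(y)-\psi(y)\cdot(\nabla f(z)-\nabla f(y)),
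\]
we obtain \eqref{DN}.
\end{proof}

Let $Y_0$ be the closed subspace of those $k\in Y$ that vanish in $\Rn_+\setminus B_1$. On this space, the linearized operator controls the full norm.

\begin{lemma}\label{lem:coercive}
For every $k\in Y_0$, $\ \|k\|_Y\le C\big\|L\big((y_n)_+^sk\big)\big\|_{C^\gamma(B_2^+)}$.
\end{lemma}

\begin{proof}
Let $v=(y_n)_+^sk$ and $g=Lv$, and assume that $\|g\|_{C^\gamma(B_2^+)}\le1$. Take a smooth domain $D$ with $B_{3/2}^+\subset D\subset B_2^+$, and $d$ as in (K6) with $d=y_n$ in $B_1^+$. Then (K6) gives $\|k\|_{C^{1+\alpha}(\overline{\Rn_+})}\le C$.

Let $y\in\Rn_+$ be such that $B_{y_n/8}(y)$ meets $B_1$. Then $B_{y_n/4}(y)\subset B_2^+$. Let $l$ be the first order Taylor polynomial of $k$ at $y$, and
\[
V(x):=y_n^{-1-\alpha}(1+x_n)_+^s\,(k-l)(y+y_nx).
\]
We have $|V|\le C(1+|x|)^\beta$. By \eqref{scaling} and Lemma \ref{lem:profile}, for some $\kappa\in\R$,
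\[
L^\flat V=y_n^{-\gamma}\big(g(y+y_n\,\cdot)-g(y)\big)+\kappa\quad\text{in }B_{1/4}.
\]
The first term on the right is bounded in $C^\gamma(B_{1/4})$, and so $|\kappa|\le C$ by Lemma \ref{lem:barrier}(a). Applying (K3) to $V\chi_{B_1}$, we get $\|V\|_{C^\beta(B_{1/8})}\le C$. Hence $y_n^s[\nabla k]_{C^{s+\alpha}(B_{y_n/8}(y))}\le C$.
\end{proof}

\section{Smoothness and analyticity of free boundaries}\label{sec:final}

We now combine Propositions \ref{prop:U} and \ref{prop:N} with Lemma \ref{lem:coercive}.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
After a rotation, $b(0)=ce_n$ with $c>0$. For small $r$, set
\[
w_r=\frac{w(r\,\cdot)}{c\,r^{1+s}},\qquad\Omega_r=\{w_r>0\},\qquad U_r=w_r^{1/(1+s)} .
\]
By Proposition \ref{prop:expansion}, $|w_r-\Psi_{e_n}|\le Cr^\alpha|x|^\beta$ in $\Rn$. Also,
\begin{equation}\label{eqwr}
H(x,\Lb w_r)=0\quad\text{in }\Omega_r\cap B_3,\qquad H(x,p)=\eps^{-1}G\big(rx,\,p_r(0)+\eps p\big),\quad\eps=c\,r^{1-s}.
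\end{equation}
This holds pointwise, because $w$ is $C^{1+s}$ near $0$. Note that $\eps\to0$ and $r/\eps\to0$ as $r\to0$.

\smallskip
\emph{Step 1: the hodograph transform.} By Proposition \ref{prop:U}, $\|U_r-x_n\|_{C^{1+\alpha}(\overline\Omega_r\cap B_{20})}\le Cr^\alpha$, and $U_r$ satisfies \eqref{Uint} there with constant $Cr^\alpha$. Hence $x\mapsto(x_1,\dots,x_{n-1},U_r(x))$ is a bi-Lipschitz $C^1$ diffeomorphism from $\overline\Omega_r\cap B_{20}$ onto a set containing $\overline{B_{10}^+}$. Its inverse has the form $y\mapsto y+h(y)e_n$, and near the origin $\partial\Omega_r$ is the graph of the restriction of $h$ to $\{y_n=0\}$.

The gradient $\nabla h(y)$ is a smooth function of $\nabla U_r(x)$, and $y_n$ is comparable to $\dist(x,\partial\Omega_r)$. So $h$ inherits the bounds on $U_r-x_n$. After multiplying $h$ by a cutoff that is supported in $B_{10}$ and equals $1$ in $B_9$, we have
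\[
h\in Y,\qquad\|h\|_Y\le Cr^\alpha .
\]
The map $\Phi=\mathrm{id}+he_n$ is a diffeomorphism of $\Rn$, and $w_r\circ\Phi=(y_n)_+^{1+s}$ in $B_8$. Thus $w_r-f\circ\Phi^{-1}$ vanishes in $B_4$. It follows that
\[
P_r:=\Lb w_r-\bL(f\circ\Phi^{-1})
\]
is smooth in $B_4$, and analytic if $\bK$ is. By dominated convergence, $P_r\to P_0:=\Lb\Psi_{e_n}-\bL f$ in $C^3(\overline B_3)$ as $r\to0$.

\smallskip
\emph{Step 2: a family of solutions.} Fix $\eta\in C_c^\infty(B_1)$ with $\eta(0)=1$. For small $t\in\R^{n-1}\times\{0\}$ and small $k\in Y_0$, set
\[
\psi=\eta\,t+(h+k)e_n,\qquad\Theta=\mathrm{id}+\psi,\qquad\cF(t,k):=H\big(\Theta,\ \bN(\psi)+P_r\circ\Theta\big)\in C^\gamma(B_2^+).
\]
Let $\Sigma_t(y)=y+\eta(y)t$ and $k(t)=h\circ\Sigma_t-h$. The diffeomorphism $\Sigma_t$ preserves $y_n$, and it is the identity outside $B_1$. Hence $f\circ\Sigma_t=f$, $k(t)\in Y_0$, and $\|k(t)\|_Y<C_1r^\alpha$ with $C_1$ independent of $r$ and $t$. For $k=k(t)$ we have $\Theta=\Phi\circ\Sigma_t$ in $\Rn_+$, and therefore $f\circ\Theta^{-1}=f\circ\Phi^{-1}$. So \eqref{eqwr} says that
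\begin{equation}\label{family}
\cF(t,k(t))=0 .
\end{equation}

We consider $\cF$ on $T\times V$, where $T=\{|t|<r^\alpha\}$ and $V=\{\|k\|_Y<C_1r^\alpha\}$. Uniformly on this set, the argument of $G$, namely
\[
\big(r\Theta,\ p_r(0)+\eps(\bN(\psi)+P_r\circ\Theta)\big),
\]
converges to the constant $(0,p_0)$ in $C^\gamma(B_2^+)$ as $r\to0$. Composition on the left with a $C^\infty$ (or analytic) function is a $C^\infty$ (or analytic) map between spaces $C^\gamma(\overline{B_2^+})$. So, by Proposition \ref{prop:N}, $\cF$ is $C^\infty$ on $T\times V$ for $r$ small, and it is analytic if the data are.

\smallskip
\emph{Step 3: the linearized operator.} For $\dot k\in Y_0$,
\[
D_k\cF(t,k)\dot k=\partial_{x_n}H\;\dot k+D_pH\big[D\bN(\psi)(\dot k\,e_n)+(\partial_nP_r\circ\Theta)\,\dot k\big].
\]
As $r\to0$, uniformly on $T\times V$, we have $\partial_{x_n}H=\frac r\eps\partial_{x_n}G\to0$, $D_pH\to\ell_0$, and $\partial_nP_r\circ\Theta\to\partial_nP_0$, all in $C^\gamma(B_2^+)$. Also $D\bN(\psi)\to D\bN(0)$ in operator norm. By Lemma \ref{lem:profile}, $\bL f+P_0$ is constant in $B_2^+$. Using \eqref{DN}, we conclude that $D_k\cF$ converges in operator norm, uniformly on $T\times V$, to
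\[
\cA\dot k:=-L(\dot k\,\partial_nf)=-(1+s)\,L\big((y_n)_+^s\dot k\big).
\]
By Lemma \ref{lem:coercive}, $\cA$ is bounded below on $Y_0$.

Fix $r$ small. By \eqref{family} and Lemma \ref{lem:ift}, the map $t\mapsto k(t)\in Y_0$ is $C^\infty$, and it is analytic if the data are. The same is then true of
\[
t\longmapsto k(t)(0)+h(0)=h(t),
\]
whose graph is $\partial\Omega_r$ near the origin.
\end{proof}

\appendix

\section{Regular dependence on parameters}

In Section \ref{sec:final} the linearized operator is not onto, so the implicit function theorem does not apply directly. Since the solutions are already known to exist, an a priori estimate is enough.

\begin{lemma}\label{lem:ift}
Let $Y_0$ and $Y_1$ be Banach spaces, and let $T\subset\R^m$ and $V\subset Y_0$ be open balls. Let $\cF:T\times V\to Y_1$ be $C^\infty$ (respectively, analytic). Assume that there are $\mu>0$ and a bounded linear map $\cA:Y_0\to Y_1$ such that
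\[
\|\cA k\|\ge2\mu\|k\|\quad\text{for }k\in Y_0,\qquad\|D_k\cF-\cA\|\le\mu\quad\text{on }T\times V .
\]
Then, any map $k:T\to V$ with $\cF(t,k(t))=0$ is $C^\infty$ (respectively, analytic).
\end{lemma}

\begin{proof}
We have $\|\cF(t,k)-\cF(t,k')\|\ge\mu\|k-k'\|$. Hence $\mu\|k(t')-k(t)\|\le\|\cF(t',k(t))\|=O(|t'-t|)$ as $t'\to t$. The operator $A(t)=D_k\cF(t,k(t))$ is bounded below by $\mu$. Applied to the difference quotients of $k$ at $t$ in the $i$-th direction, it gives a family converging to $g_i(t)=-\partial_{t_i}\cF(t,k(t))$. So the difference quotients converge, and $A\,\partial_ik=g_i$.

Suppose that $A\xi=g$, with $A$ and $g$ of class $C^j$. The identity
\[
A(t')\big(\xi(t')-\xi(t)\big)=g(t')-g(t)-\big(A(t')-A(t)\big)\xi(t)
\]
shows that $\xi$ is continuous. If $j\ge1$, it also shows that $\partial_i\xi$ exists and $A\,\partial_i\xi=\partial_ig-(\partial_iA)\xi$. By induction, $\xi\in C^j$. Applying this to $\xi=\partial_ik$, we see that $k\in C^j$ implies $k\in C^{j+1}$. Thus $k\in C^\infty$.

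Let now $\cF$ be analytic. Locally uniformly in $t$, its Taylor coefficient of bidegree $(i,l)$ at $(t,k(t))$ is a multilinear map $\cF_{il}$ of norm at most $M^{1+i+l}$. Fix a unit vector $e$, and let $k_j=\partial_e^jk(t)/j!$. Differentiating the equation $j\ge1$ times gives
\[
A(t)k_j=-\sum_{(i,l)\ne(0,1)}\ \sum_{\substack{j_1,\dots,j_l\ge1\\ i+j_1+\dots+j_l=j}}\cF_{il}(e,\dots,e;k_{j_1},\dots,k_{j_l}),
\]
and the right-hand side involves only $k_1,\dots,k_{j-1}$. By induction $\|k_j\|\le a_j$, where $a(\tau)=\sum_{j\ge1}a_j\tau^j$ solves the scalar equation
\[
\mu\,a=\sum_{(i,l)\ne(0,0),(0,1)}M^{1+i+l}\tau^ia^l .
\]
This series has a positive radius of convergence, by the analytic implicit function theorem in $\R^2$. Hence $\|\partial_e^jk(t)\|\le C^{j+1}j!$, locally uniformly in $t$ and uniformly in $e$, and $k$ is analytic.
\end{proof}

\end{document}
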